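\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\cro}{\operatorname{cr}}
\newcommand{\icr}{\operatorname{cr}_{-}}
\newcommand{\D}{\mathcal{D}}

\begin{document}

\title{Adjacent crossings matter only up to a constant factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \emph{independent crossing number} $\icr(G)$ of a graph $G$ is the least number of crossings in a drawing of $G$ in the plane, if crossings of edges with a common endpoint are not counted. Whether it always equals the crossing number $\cro(G)$ is an open problem that goes back to a remark of Tutte from 1970. We prove that $\cro(G)=O(\icr(G))$ for every simple graph $G$. This improves the quadratic bound that follows from the work of Pelsmajer, Schaefer and \v{S}tefankovi\v{c}, and it is optimal up to the constant.

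The proof relies on a structure theorem. In a suitable optimal drawing, the crossings along the edges switch between the two endpoints only $O(\icr(G))$ times in total.
\end{abstract}

\tableofcontents

\section{Introduction}

A recurring theme in graph drawing is that some crossings carry no information about the graph and can be ignored. The prototype is the Hanani--Tutte theorem~\cite{C34,T70}. In deciding planarity, it lets us disregard pairs of edges that cross evenly, and also all crossings of adjacent edges. Such statements have been sought in many constrained settings, for example for $x$-bounded drawings~\cite{F16} and for approximations of maps of graphs~\cite{FK18}. Adjacent edges are usually the hard part, and they make the difference between the weak and the strong variants of these theorems.

The basic quantitative question about adjacent crossings is still open. The \emph{crossing number} $\cro(G)$ is the least number of crossings in a drawing of $G$ in the plane. The \emph{independent crossing number} $\icr(G)$ is defined in the same way, except that only crossings of edges without a common endpoint are counted. Tutte~\cite{T70} took the view that ``crossings of adjacent edges are trivial, and easily got rid of''. In its most literal reading, this says that $\cro(G)=\icr(G)$. The parameter $\icr$ was singled out by Pach and T\'oth~\cite{PT00}; see also~\cite{S26,Sz04}.

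The obvious argument fails for the following reason. If the edges $uv$ and $ua$ cross, we can remove the crossing by exchanging their pieces between it and $u$. However, the piece of $uv$ may be crossed by many edges incident to $v$. These crossings were free of charge before the exchange, and afterwards they count. The difficulty is genuine when crossings are counted by parity. Fulek, Pelsmajer, Schaefer and \v{S}tefankovi\v{c}~\cite{FPSS12} showed that ignoring adjacent edges can decrease the odd crossing number.

The best published general bound that we know is
$$\cro(G)\le \binom{2\icr(G)}{2}.$$
It is due to Pelsmajer, Schaefer and \v{S}tefankovi\v{c}~\cite{PSS10}, who proved it even for the independent odd crossing number. The equality $\cro=\icr$ was recently established for complete and complete bipartite graphs~\cite{SS26}. Sub-quadratic bounds in terms of the pair crossing number, such as~\cite{SP22}, do not apply to $\icr$, because they count adjacent pairs.

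\subsection{Results}

All graphs are finite and simple, and the constants hidden in $O(\cdot)$ are absolute. The remaining definitions are in Section~\ref{sec:notation}. We show that Tutte's view is correct up to a constant factor.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every graph $G$ satisfies
$$\icr(G)\le \cro(G)\le C\cdot\icr(G).$$
\end{theorem}

There is no assumption on the degrees and no additive term depending on the size of $G$. Hence, every lower bound on the order of magnitude of a crossing number remains valid if adjacent crossings are ignored. We do not settle whether $C=1$, and the constant given by our proof is very large.

The proof has two main ingredients. Call a drawing of $G$ \emph{tight} if it has $\icr(G)$ independent crossings and, subject to this, the least number of crossings. A \emph{mixed segment} is a piece of an edge $uv$ between two consecutive crossings, one with an edge incident to $u$ and the other with an edge incident to $v$.

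\begin{theorem}\label{thm:structure}
A tight drawing of $G$ has $O(\icr(G))$ mixed segments.
\end{theorem}

The second ingredient says that a pair of adjacent edges can be separated at a constant price, no matter how many times its edges cross.

\begin{theorem}\label{thm:pairs}
If $G$ has a drawing with $k$ independent crossings in which $q$ pairs of adjacent edges cross, then $\cro(G)\le k+2q$.
\end{theorem}

Theorem~\ref{thm:pairs} does not suffice by itself, since a vertex of degree $d$ can contribute $\binom d2$ to $q$. We prove Theorem~\ref{thm:structure} in Section~\ref{sec:structure} and a refined form of Theorem~\ref{thm:pairs} in Section~\ref{sec:pairs}. In Section~\ref{sec:main} we combine them, using a partial orientation of $G$ to deal with vertices of large degree.

\section{Preliminaries}

\subsection{Notation}\label{sec:notation}

\paragraph{Drawings.}
We draw graphs on the sphere. Edges are simple arcs that do not pass through vertices. Their interiors have finitely many common points, and each such point is a proper crossing of exactly two edges. Two distinct edges are \emph{adjacent} if they share an endpoint, and \emph{independent} otherwise. We use the same words for their crossings. If a redrawing makes an edge cross itself, we tacitly delete the resulting loops, which can only remove crossings.

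\paragraph{Colors, segments and clusters.}
The \emph{color} of an adjacent crossing is the common endpoint of its two edges. The crossings cut the edges into \emph{segments}. A segment whose ends are both adjacent crossings is \emph{pure} if they have the same color, and \emph{mixed} otherwise. A \emph{cluster} is a connected component of the plane graph formed by the adjacent crossings and the pure segments. All crossings in a cluster have the same color.

\paragraph{Rooms and chords.}
A \emph{room} is a closed disc or annulus that contains no vertex and no independent crossing, and whose boundary avoids the crossings and meets the edges transversally. A \emph{chord} is a connected component of the intersection of an edge with the room. It is a \emph{$u$-chord} if its edge is incident to $u$. Two chords can cross only if they belong to adjacent edges. Since $G$ is simple, we have the following.

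\begin{observation}\label{obs:two}
If $w$ is not a $u$-chord, then the $u$-chords crossing $w$ belong to at most two edges. If $w$ and $w'$ belong to independent edges, then the chords crossing both belong to at most four edges.
\end{observation}

\paragraph{Separators.}
We use the following theorem of Lipton and Tarjan~\cite{LT80}. For every $r\ge 1$, a planar graph with $n$ vertices has a set of $O(n/\sqrt r)$ vertices whose removal leaves components with at most $r$ vertices each.

\subsection{Hanani--Tutte}

The Hanani--Tutte theorem~\cite{C34,T70} states that a graph is planar if it has a drawing in which every two independent edges cross an even number of times. In particular, $\icr(G)=0$ implies $\cro(G)=0$, and Theorem~\ref{thm:main} is a quantitative form of this implication. By deleting one edge for every independent crossing and applying Euler's formula, we obtain the following well-known bound.

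\begin{observation}\label{obs:euler}
A graph with $n$ vertices that has a drawing with $k$ independent crossings has at most $3n+k$ edges.
\end{observation}

\subsection{Necessary conditions for tightness}

Throughout this subsection, $\D$ is a tight drawing.

\begin{lemma}\label{lem:cover}
An edge that has no independent crossing in $\D$ has no crossing at all.
\end{lemma}

\begin{proof}
Suppose that $e=uv$ has $j>0$ crossings, all of them adjacent. Consider the $(j+1)$-fold cyclic cover of the sphere branched at $u$ and $v$. It is again a sphere, and the $j+1$ lifts of $e$ cut it into $j+1$ sheets.

The drawing of $G-\{u,v\}$ is disjoint from $e$, so we can lift it to one sheet. We lift every other edge $f\neq e$ starting from its endpoint in $G-\{u,v\}$. The lift ends at the correct vertex, since each of $u$ and $v$ has only one preimage. Every point of $f$ is lifted exactly once. Therefore, no two edges cross more often than in $\D$, and the lifts of $e$ are crossed $j$ times in total. We draw $e$ as a lift that is not crossed. This contradicts the tightness of $\D$.
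\end{proof}

The next lemma and its proof come from the work of Schaefer and \v{S}tefankovi\v{c} on string graphs~\cite{SS04}.

\begin{lemma}\label{lem:exp}
If a sub-arc of an edge is crossed by at most $s$ distinct edges, then it contains fewer than $2^s$ crossings.
\end{lemma}

\begin{proof}
Otherwise, two prefixes of the sequence of crossings have the same vector of parities. Hence, the edge $e$ in question has a sub-arc that contains a crossing and is crossed by every edge an even number of times. Let $\Omega$ be a thin disc around this sub-arc, which the other edges traverse in disjoint short arcs. There is a homeomorphism $\iota$ from the closed exterior of $\Omega$ onto $\Omega$ that exchanges the two ends of every short arc. (For a round $\Omega$, take the inversion in its boundary followed by the reflection in $e$.)

Let $\alpha_0,\ldots,\alpha_{2j}$ be the pieces of an edge $f\ne e$ outside $\Omega$, in their order along $f$. We redraw $f$ as $\alpha_0,\iota(\alpha_1),\alpha_2,\iota(\alpha_3),\ldots,\alpha_{2j}$. Together, the new edges meet the boundary of $\Omega$ in one end of each short arc. We replace $e\cap\Omega$ by that one of the two boundary arcs joining its ends which contains at most half of these points. No two edges cross more often than before, and $e$ has fewer crossings. This is a contradiction.
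\end{proof}

\begin{lemma}\label{lem:once}
In a room that is a disc, two chords cross exactly once if their ends alternate on the boundary, and they are disjoint otherwise.
\end{lemma}

\begin{proof}
If not, view the room as a convex disc and redraw all chords straight. No two chords cross more often than before, and the number of crossings decreases.
\end{proof}

In a disc, a chord \emph{separates} two other chords if it is disjoint from both and they lie on its opposite sides.

\begin{lemma}\label{lem:interval}
In a room that is a disc, let $e_1$ and $e_2$ be disjoint chords crossing a chord $w$. Let $S$ consist of $e_1$, $e_2$ and all chords separating them. If the chords in $S$ belong to at most $s$ edges, then $|S|<2^s$.
\end{lemma}

\begin{proof}
Orient $w$ so that it meets $e_1$ before $e_2$. For chords $f$ and $f'$ crossing $w$, put $f<f'$ if they are disjoint and $w$ meets $f$ first. By Lemma~\ref{lem:once} this is a partial order, and $S$ is its interval between $e_1$ and $e_2$. Hence, there is a linear extension in which the members of $S$ are consecutive.

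Place the crossings on $w$ in this linear order, and redraw the chords straight in each of the two discs into which $w$ cuts the room. Two chords that were disjoint stay disjoint, since their order on $w$ is preserved whenever both cross $w$. Two chords that crossed still cross exactly once, possibly on the other side of $w$. Thus, the new drawing is tight. We apply Lemma~\ref{lem:exp} to the sub-arc of $w$ that carries exactly the crossings with $S$.
\end{proof}

\begin{corollary}\label{cor:local}
The following holds in a room that is a disc.
\begin{itemize}
\item[(i)] If chords $w$ and $w'$ belong to independent edges, then at most $60$ chords cross both.
\item[(ii)] If only $u$-chords end on a boundary arc $I$, and $w$ is not a $u$-chord, then $w$ crosses at most $6$ chords ending on $I$.
\end{itemize}
\end{corollary}

\begin{proof}
(i) Otherwise, by Observation~\ref{obs:two}, sixteen of these chords belong to the same edge, and so they are pairwise disjoint. Let $e_1$ and $e_2$ be the first and the last of them along $w$. Every chord separating $e_1$ and $e_2$ crosses both $w$ and $w'$. This contradicts Lemma~\ref{lem:interval} with $s=4$.

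(ii) Otherwise, four of these chords belong to the same edge. Every chord separating the first and the last of them along $w$ crosses $w$ and ends on $I$. By Observation~\ref{obs:two}, this contradicts Lemma~\ref{lem:interval} with $s=2$.
\end{proof}

\section{Structure of tight drawings}\label{sec:structure}

In this section we prove Theorem~\ref{thm:structure}. We first show that the number of mixed segments in a disc is sub-quadratic in the number of monochromatic arcs on its boundary. Planar separators then turn this into a global linear bound. This step is in the spirit of Gromov's theorem that a sub-quadratic isoperimetric inequality implies a linear one~\cite{G87}.

Suppose that every segment meeting the boundary of a room is mixed and meets the boundary exactly once. We give each end of a chord the color of the nearest crossing outside the room on its edge. The room is a \emph{$t$-room} if the ends of its chords are covered by at most $t$ disjoint boundary arcs, called \emph{ports}, each containing ends of only one color.

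A chord with an end $x$ of color $u$ is a $u$-chord. The first chord that crosses it, starting from $x$, is the \emph{guard} of $x$. Since $x$ lies in a mixed segment, the guard exists and is not a $u$-chord. In particular, the guard has no end on a port of color $u$.

\subsection{Discs}

\begin{lemma}\label{lem:chords}
A $t$-room that is a disc has at most $12t\lceil\log_2 t\rceil$ chords. If $t\le 2$, it has no chord.
\end{lemma}

\begin{proof}
No chord has both ends on the same port, since by Lemma~\ref{lem:once} the guard of either end would also have an end there. If $t\le2$, every chord therefore joins the two ports, and no chord can serve as a guard. This proves the second claim.

Divide the boundary into two arcs $L$ and $R$ without cutting a port. Select $t'$ ports, and let $\mathcal F$ be the set of chords joining a selected port in $L$ to a selected port in $R$. We show that $|\mathcal F|\le 12t'$. The first claim then follows by repeatedly halving the sequence of ports.

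Let $e\in\mathcal F$ have ends $x\in L$ and $y\in R$, with guards $w_x$ and $w_y$. It is impossible that $w_x$ has both ends in $R$ and $w_y$ has both ends in $L$. Indeed, the two guards would then be disjoint, and $w_y$ would have $x$ and $w_x$ on opposite sides. Starting from $x$, the chord $e$ would meet $w_y$ before $w_x$.

By symmetry, assume that $w_x$ has an end in $L$. Let $I$ be the port containing $x$, and order the chords of $\mathcal F$ ending on $I$ by their ends in $R$. Recall that $w_x$ has no end on $I$. If both ends of $w_x$ are in $L$, then $w_x$ crosses all of these chords. Otherwise, it crosses $e$ and all the chords on one side of $e$ in this order. By Corollary~\ref{cor:local}(ii), $e$ is among the first six or the last six chords at $I$. Thus, each selected port accounts for at most $12$ members of $\mathcal F$.
\end{proof}

\begin{lemma}\label{lem:disc}
A $t$-room that is a disc contains $O(t^{7/4})$ mixed segments.
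\end{lemma}

\begin{proof}
Let $e$ be a chord of an edge $uv$, and suppose that it contains $s_e$ mixed segments. Choose $\lfloor s_e/4\rfloor$ disjoint sub-arcs of $e$, each containing three mixed segments. Each of them has at least four crossings, and both colors occur among these. By Lemma~\ref{lem:exp}, it cannot be crossed only by two edges of the form $ua$ and $va$. Hence, the $i$th sub-arc is crossed by chords $w_i$ and $w_i'$ of edges $ua_i$ and $vb_i$ with $a_i\ne b_i$.

Fix a linear order of the vertices of $G$. We keep either the indices with $a_i<b_i$ or those with $a_i>b_i$, so that $y_e\ge\frac12\lfloor s_e/4\rfloor$ indices remain. Two remaining indices $i\ne j$ cannot satisfy both $a_i=b_j$ and $a_j=b_i$. So at least one of the pairs $\{w_i,w_j'\}$ and $\{w_j,w_i'\}$ belongs to independent edges. By Lemma~\ref{lem:once} all the chords $w_i,w_i'$ are distinct. Thus, there are at least $y_e+\binom{y_e}2\ge y_e^2/2$ pairs of chords of independent edges such that $e$ crosses both members of the pair.

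Let $b$ be the number of chords. Corollary~\ref{cor:local}(i) gives $\sum_e y_e^2\le 60b^2$. By the Cauchy--Schwarz inequality, $\sum_e s_e=O(b^{3/2})$. The claim follows from Lemma~\ref{lem:chords}.
\end{proof}

\subsection{Annuli}

For annuli, any bound depending only on $t$ will do.

\begin{lemma}\label{lem:annulus}
In a $t$-room that is an annulus, every chord has fewer than $2^{4t^2}$ crossings.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:exp} it is enough to show that the chords joining two given ports $I$ and $J$, possibly equal, belong to at most four edges. If the ports have different colors, the edge is determined by them. So suppose that both have color $u$, and that they are joined by five chords of distinct edges. A guard of an end of one of these chords has no end on $I\cup J$. By Observation~\ref{obs:two}, it crosses at most two of the five chords. We find a guard that crosses at least three.

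No two chords bound a bigon in the room, since a small neighborhood of the bigon would violate Lemma~\ref{lem:once}. By the standard innermost bigon argument~\cite[Section~1.2]{FM12}, any two lifts of chords to the universal cover of the annulus cross at most once.

Suppose first that $I$ and $J$ lie on the same boundary circle. If ends may slide within the ports, there are at most two homotopy classes of simple arcs from $I$ to $J$. So three of our chords have lifts joining the same lift of $I$ to the same lift of $J$. Take a guard of an end of one of the three. Some lift of this guard separates the two lifted ports, and so the guard crosses all three chords.

Suppose now that $I$ and $J$ lie on different circles. Lift the five chords so that they start on the same lift $\tilde I$ of $I$, and order them by their other ends. Let $e$ be the third chord, whose lift ends on a lift $\tilde J$ of $J$, and let $w$ be a guard of an end of $e$. Some lift of $w$ separates $\tilde I$ from $\tilde J$. If $w$ joins the two circles, this lift also separates $\tilde I$ from all lifts of $J$ on one side of $\tilde J$. Then $w$ crosses at least three of our chords. Otherwise, $w$ cuts off from the annulus a disc containing $I$ or $J$, and it crosses all five.
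\end{proof}

\subsection{Proof of Theorem~\ref{thm:structure}}

In a tight drawing, different components do not cross and each is drawn tightly. So we may assume that $G$ is connected. Let $k=\icr(G)$. By Lemma~\ref{lem:cover} we may assume that $k\ge1$, and the subgraph $H$ formed by the crossed edges has at most $2k$ edges.

We call the vertices of $H$ and the independent crossings \emph{anchors}. There are at most $5k$ anchors, and at most $8k$ segments of $H$ end at an anchor. Every vertex of $G$ is joined to an anchor by a possibly trivial path of uncrossed edges.

Let $K$ be the plane multigraph whose nodes are the clusters and whose edges are the mixed segments. We obtain its embedding by contracting a spanning tree of each cluster. It has no loops. Let $n$ be its number of nodes.

\paragraph{Reduction to the number of clusters.}
We claim that each disc bounded by two parallel edges $\sigma,\sigma'$ of $K$ contains a node or an anchor in its interior. If not, take an innermost such disc. Consider the face of the drawing that is incident to $\sigma$ on the side of this disc. Its boundary walk passes from one cluster to the other along $\sigma$, and it can return only along $\sigma'$. The segments $\sigma$ and $\sigma'$ lie on the same edge of $G$, which is determined by the colors of the two clusters. We can shortcut this edge through the face and remove a crossing, which contradicts tightness.

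Adding the anchors to $K$ as isolated nodes and applying Euler's formula, we see that $K$ has at most $3(n+5k)$ edges. It remains to prove that $n=O(k)$.

\paragraph{Cutting $K$ into pieces.}
Let $r\ge3$ be a constant to be chosen later. Let $X$ be a set of $O(n/\sqrt r)$ nodes such that every component $Q$ of $K-X$ has $|Q|\le r$ nodes. Let $t(Q)$ be the number of neighbors of $Q$ in $X$. Contracting the components with $t(Q)\geq 3$ gives a simple planar bipartite graph between them and $X$. Hence,
\begin{equation}\label{eq:sum}
\sum_{Q:\ t(Q)\ge3}t(Q)\le 6|X|.
\end{equation}

Let $N(Q)$ be a thin regular neighborhood of the union of the clusters in $Q$ and the segments between them. The components of its complement are discs. We call such a disc \emph{occupied} if it contains an anchor.

We call $Q$ \emph{exceptional} if a segment joins it to an anchor, or if it has at least three occupied discs. There are at most $8k$ components of the first kind. To count those of the second kind, consider the tree that records the adjacencies between the sets $N(Q)$ and the regions of the complement of their union. They are branching nodes of the subtree spanned by the regions that contain anchors, so there are at most $5k$ of them. Thus, the exceptional components have at most $13kr$ nodes in total.

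Let $Q$ be non-exceptional, and let $R(Q)$ be the union of $N(Q)$ and its unoccupied discs. This is a disc or an annulus. It contains no anchor, and its boundary meets only mixed segments going from $Q$ to $X$. Hence it contains no vertex, and it is a room.

Along a boundary circle of $R(Q)$, list the nodes of $X$ to which these segments lead. Clusters are disjoint and connected, so this cyclic sequence has no subsequence of the form $A,B,A,B$. Such a sequence with $t$ distinct symbols consists of at most $2t$ constant blocks, and of at most two blocks if $t\le 2$. Therefore $R(Q)$ is a $2t(Q)$-room. Moreover, if $R(Q)$ is a disc, then $t(Q)\ge3$ by Lemma~\ref{lem:chords}.

\paragraph{Discs, and annuli with many neighbors.}
If $R(Q)$ is a disc, then $|Q|=O(t(Q)^{7/4})$ by Lemma~\ref{lem:disc}, since $Q$ is connected. Hence,
$$|Q|=|Q|^{3/7}\,|Q|^{4/7}=O\big(r^{3/7}\,t(Q)\big).$$
The same bound is trivial if $R(Q)$ is an annulus and $t(Q)\ge r$. By~(\ref{eq:sum}), these components and $X$ together have $O(r^{3/7}|X|)=O(r^{-1/14}n)$ nodes. We now fix $r$ so that this is at most $n/2$.

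\paragraph{Annuli with few neighbors.}
For each remaining component, $R(Q)$ is an annulus and $t(Q)<r$. Such a component splits the anchors into two nonempty sets. The splits are realized by disjoint closed curves, so there are at most $10k$ different ones.

The components $Q_1,\ldots,Q_j$ that give the same split are nested, say in this order. The annulus extending from $R(Q_1)$ to $R(Q_j)$, including both, is a $4r$-room. Take a crossing in $Q_{\lceil j/2\rceil}$, and follow a chord from it to the boundary of this room. On the way we meet a crossing in each of at least $j/2$ of the components. Lemma~\ref{lem:annulus} gives $j\le 2^{64r^2+1}$.

Altogether, $n\le n/2+13kr+10kr\cdot 2^{64r^2+1}$. Hence $n=O(k)$. \qed

\section{Separating pairs of adjacent edges}\label{sec:pairs}

In this section we prove Theorem~\ref{thm:pairs}. We associate a redrawing with every edge, and we show that these redrawings do no harm on average. An averaging argument in a similar spirit was used by Gutowski, Jilg, Rutter and Wolff~\cite{GJRW26} for the pair crossing number in the annulus.

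Let $\D$ be any drawing of $G$, and let $\Pi$ be a set of pairs of adjacent edges such that each pair crosses in $\D$. Two edges forming a pair in $\Pi$ are \emph{partners} at their common endpoint. Let $d(e)$ be the number of partners of $e$. Let $p(\D)$ be the number of crossings between edges that are not partners.

\begin{lemma}\label{lem:average}
Let $T$ be a set of edges containing every edge that has partners at both of its endpoints. Then
$$\cro(G)\le p(\D)+\sum_{e\in T}d(e).$$
\end{lemma}

Theorem~\ref{thm:pairs} is the case in which $\Pi$ consists of all crossing pairs of adjacent edges and $T=E(G)$.

\begin{proof}
We proceed by induction on $|\Pi|$, the case $\Pi=\emptyset$ being trivial. Let $e$ and $f$ be partners at $u$. Let $x_{fe}$ be the first crossing with $e$ that we meet when traversing $f$ towards $u$. For a crossing $x$ of $e$ and $f$, let $e[x]$ and $f[x]$ be the sub-arcs from $x$ to $u$. By the definition,
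\begin{equation}\label{eq:nested}
e[x_{fe}]\subseteq e[x_{ef}]\qquad\text{and}\qquad f[x_{ef}]\subseteq f[x_{fe}].
\end{equation}

\paragraph{Definition of $\D_e$.}
Let $e=uv$ have $n_u$ partners at $u$ and $n_v$ partners at $v$, where $n_u+n_v>0$. We cut every partner $f$ just before $x_{fe}$ and delete the rest of it. Then we continue $f$ by a \emph{tail} that runs closely along $e[x_{fe}]$, on the side of $e$ from which $f$ arrives.

The retained pieces of the partners do not cross $e$. Hence, the tails cross neither $e$ nor these pieces. We draw the tails so that two tails going to the same endpoint do not cross, and two tails going to different endpoints cross at most once. Apart from this, a tail crosses only non-partners of $e$, next to their crossings with $e$.

Let $\D_e$ be the resulting drawing, equipped with the set of those pairs in $\Pi$ that still cross. This set is smaller than $\Pi$. By the induction hypothesis, it is enough to show that the changes of $p(\D)+\sum_{f\in T}d(f)$, summed over all the drawings $\D_e$, add up to at most zero.

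\paragraph{The change of $p$.}
For partners $e,f$ and a sub-arc $\alpha$ of $e$ or $f$, let $\lambda_{ef}(\alpha)$ be the number of crossings of $\alpha$ with edges that are partners of neither $e$ nor $f$. Thus $\lambda_{ef}=\lambda_{fe}$.

Let $g(e)$ be the number of crossings in $\D$ between two partners of $e$ that are not partners of each other, counting only the crossings that lie on at least one of the pieces deleted in $\D_e$. Then
$$p(\D_e)-p(\D)\le\sum_{f}\Big(\lambda_{ef}(e[x_{fe}])-\lambda_{ef}(f[x_{fe}])\Big)+n_un_v-g(e),$$
where $f$ runs over the partners of $e$. When we sum over $e$, a pair $\{e,f\}\in\Pi$ contributes
$$\lambda_{ef}(e[x_{fe}])-\lambda_{ef}(f[x_{fe}])+\lambda_{ef}(f[x_{ef}])-\lambda_{ef}(e[x_{ef}]).$$
This is at most zero by~(\ref{eq:nested}). It remains to compensate for the term $n_un_v-g(e)$ of each edge $e$. If $e\notin T$, then $n_un_v=0$ and there is nothing to do.

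\paragraph{The change of $d(e)$.}
Let $e=uv\in T$, and let $\delta(e)$ be the decrease of $d(e)$ summed over all the drawings $\D_f$. The drawing $\D_e$ itself contributes $n_u+n_v$ to $\delta(e)$.

Consider two partners $f$ and $f'$ of $e$ at the same endpoint, say $u$. Name them so that $x_{ef}$ precedes $x_{ef'}$ as $e$ is traversed towards $u$. In $\D_f$, the retained piece of $e$ does not cross $f'$. If $f'$ is a partner of $f$, then the tail of $e$ does not cross $f'$ either.

So there are two possibilities. Either $e$ loses the partner $f'$ in $\D_f$, or $f'$ is not a partner of $f$ and it crosses $f[x_{ef}]$. In the second case the crossing is counted by $g(e)$, by~(\ref{eq:nested}). Different pairs $\{f,f'\}$ give different losses and different crossings. Therefore,
$$\delta(e)+g(e)\ \ge\ n_u+n_v+\binom{n_u}2+\binom{n_v}2\ \ge\ n_un_v,$$
as required.
\end{proof}

\section{Graphs with arbitrary degrees}\label{sec:main}

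In Lemma~\ref{lem:average}, an edge whose partners are all at one endpoint costs nothing. We would like most edges to be of this kind. By Theorem~\ref{thm:structure}, we can afford to pay for the crossings of color $u$ on a bounded number of edges at every vertex $u$. We first choose these edges so that the rest of the graph has small degrees.

\subsection{A partial orientation}

The following lemma is proved by the random sampling argument familiar from the crossing lemma. Lower bounds on the crossing number in terms of the degree sequence were studied by Pach, Solymosi and Tardos~\cite{PST10}.

\begin{lemma}\label{lem:orient}
Let $H$ be a graph with at most $4k$ vertices and $2k$ edges that has a drawing with $k$ independent crossings. Then some edges of $H$ can be oriented so that every out-degree is at most four and
$$\sum_v c_v^2=O(k),$$
where $c_v$ is the number of unoriented edges at $v$.
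\end{lemma}

\begin{proof}
Among the partial orientations with out-degrees at most four, choose one minimizing $Y=\sum_vc_v^2$. Let $vu$ be an unoriented edge. Then $v$ has four outgoing edges, since otherwise we could orient $vu$. Moreover, every outgoing edge $vw$ satisfies $c_w+1\ge c_u$, since otherwise orienting $vu$ instead of $vw$ would decrease $Y$.

For every $v$ with $c_v>0$, sort the unoriented edges $vu$ by decreasing $c_u$ and cut the list into groups of four, the last group being possibly incomplete. Put the group of the four outgoing edges of $v$ in front. We call every complete group a \emph{claw} with center $v$. Its \emph{weight} is the minimum of $c_w+1$ over its four leaves $w$.

For an unoriented edge $vu$, the number $c_u$ is at most the weight of the claw preceding its group. Hence,
$$Y=\sum_v\ \sum_{vu\text{ unoriented}}c_u\le 4W,$$
where $W$ is the total weight of the claws.

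A claw has \emph{level} $i\ge0$ if its weight lies in $[2^i,2^{i+1})$. Let $a_i$ be the number of claws of level $i$. Their leaves lie in the set $S_i=\{w: c_w+1\ge2^i\}$. Let $k_i$ be the number of independent crossings between two claws of level $i$, summed over all pairs of such claws. Every edge is in at most two claws, so $\sum_ik_i\le4k$.

Take any set of claws of level $i$. Suppose that $a'$ of them have their center outside $S_i$, and that $a''$ have it in $S_i$. Their union has at most $|S_i|+a'$ vertices and at least $4a'+2a''$ edges. By Observation~\ref{obs:euler}, it has at least $a'+a''-3|S_i|$ independent crossings.

Now choose each claw of level $i$ independently with probability $\rho$. The edges of one claw are pairwise adjacent, so taking expectations gives $\rho a_i\le3|S_i|+\rho^2k_i$. We take $\rho=1$ if $k_i\le |S_i|$, and $\rho=\sqrt{|S_i|/k_i}$ otherwise. This gives
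$$a_i\le4|S_i|+4\sqrt{|S_i|k_i}.$$
We have $\sum_i2^i|S_i|\le2\sum_v(c_v+1)=O(k)$ and $\sum_i4^i|S_i|\le2\sum_v(c_v+1)^2=O(Y+k)$. By the Cauchy--Schwarz inequality,
$$Y\le 4\sum_i2^{i+1}a_i=O\Big(k+\sqrt{k(Y+k)}\Big).$$
Hence $Y=O(k)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Only the upper bound needs a proof. Let $\D$ be a tight drawing of $G$, and let $k=\icr(G)$. By Lemma~\ref{lem:cover}, the subgraph $H$ formed by the crossed edges has at most $2k$ edges. We orient some of its edges by Lemma~\ref{lem:orient}. All the redrawings below take place in a small neighborhood of $H$ and keep the other edges uncrossed, so we ignore these edges.

An unoriented edge is \emph{active} at both of its endpoints. An oriented edge is active only at its head. Two adjacent edges form a \emph{free pair} if both are active at their common endpoint. A crossing is \emph{free} if its edges form a free pair, and \emph{paid} otherwise. We prepare the drawing for Lemma~\ref{lem:average} in three steps.

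\paragraph{Reducing the number of paid crossings.}
Surround a spanning tree of every cluster by a thin disc. Whenever an edge passes through a cluster, we replace this passage by an arc inside the disc. Every passage is followed on its edge by a segment that is mixed, or that ends at a vertex or an independent crossing. By Theorem~\ref{thm:structure}, there are $O(k)$ passages.

If an edge visits a disc more than once, we shortcut it inside the disc. Then we draw the arcs in each disc so that any two cross at most once. In the disc of a cluster of color $u$, every paid crossing involves one of the at most four edges oriented away from $u$. So the number of paid crossings in a disc is at most four times the number of its arcs. Outside the discs there are at most $k$ crossings. Thus, the new drawing has $O(k)$ paid crossings.

\paragraph{Separating edges with the same head.}
Suppose that two oriented edges $f$ and $f'$ with the same head $u$ cross. We exchange their pieces between the crossing and $u$, and we pull them apart where they touch. A third edge forms a free pair with $f$ if and only if it does so with $f'$. Hence the number of paid crossings does not increase, while the total number of crossings decreases.

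Repeating this, we obtain a drawing $\D_1$ with $P=O(k)$ paid crossings in which no two edges with the same head cross.

\paragraph{Reducing the number of partners.}
We process the endpoints of the unoriented edges one by one. Every unoriented edge $e$ has a \emph{middle part}, which is initially the whole of $e$ in $\D_1$.

To process an endpoint $v$ of $e$, we traverse the current middle part towards $v$. We list the edges with head $v$ in the order in which we first meet them. If the list has at most $c_v$ members, we do nothing. Otherwise, we choose one of its first $c_v$ members uniformly at random. We cut the middle part at its first crossing with the chosen edge $h$, and we let $e$ \emph{follow} $h$ from there to $v$. In both cases, the middle part now meets at most $c_v$ edges with head $v$.

After all the choices are made, we draw the followers of each oriented edge parallel to it. Let $\D_2$ be the resulting drawing. All its crossings lie near crossings of $\D_1$.

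Let $X_h$ be the number of followers of $h$, which is zero if $h$ is unoriented. If $h$ has head $v$, then $X_h$ is a sum of $c_v$ indicators. Conditioned on all earlier choices, each of them equals one with probability at most $1/c_v$. Hence $\mathbb E[X_h]\le1$. A single choice cannot select two edges, so also $\mathbb E[X_hX_{h'}]\le1$ for $h\ne h'$.

A paid crossing of $h$ and $h'$ in $\D_1$ gives rise to at most $(1+X_h)(1+X_{h'})$ crossings in $\D_2$. Therefore, we can fix the choices so that at most $4P$ crossings of $\D_2$ lie near the paid crossings of $\D_1$.

Now consider a free crossing $y$ of $\D_1$ with color $v$. All the edges passing near $y$ in $\D_2$ are active at $v$, so all the crossings there are free. At most one of the two edges forming $y$ is oriented, and its followers run parallel to it. Hence, an unoriented edge $e$ can cross an oriented edge near $y$ only if $y$ lies on the middle part of $e$. It follows that, near all the free crossings of $\D_1$ together, an unoriented edge $uv$ crosses at most $2c_u+2c_v$ distinct edges.

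\paragraph{Applying Lemma~\ref{lem:average}.}
Let $\Pi$ be the set of free pairs that cross in $\D_2$, and let $T$ be the set of unoriented edges. An oriented edge has partners only at its head, so the lemma applies. We have $p(\D_2)\le4P$. Each of the at most $4P$ crossings near the paid crossings of $\D_1$ adds at most two to $\sum_{e\in T}d(e)$. Consequently,
$$\cro(G)\le 4P+8P+\sum_{uv\in T}(2c_u+2c_v)=12P+2\sum_vc_v^2=O(k).$$
This completes the proof. \qed

\section{Open problems}

The main question remains whether Theorem~\ref{thm:main} holds with $C=1$. Even a moderate explicit constant would be of interest. The size of ours comes mostly from Lemma~\ref{lem:annulus} and the choice of $r$. We also do not know whether the theorem extends to multigraphs, since Observations~\ref{obs:two} and~\ref{obs:euler} use that $G$ is simple. Finally, does a linear bound hold if we count crossing \emph{pairs} of independent edges instead of their crossings?

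\end{document}
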